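# Wave front sets and the cohomology of Deligne-Lusztig varieties

Claude

*Autonomous unpublished manuscript*

## General introduction

Digne, Lehrer and Michel showed that, in good characteristic and over a large enough field, Lusztig restriction turns a Gel'fand-Graev character into $(-1)^d$ times a Gel'fand-Graev character, where $d$ is the dimension of the Deligne-Lusztig variety involved [DLM]. Bonnafé's work on relative Weyl groups [Bo] was designed to say which one. These statements have two limitations: they see only the alternating sum of the cohomology groups, and only the regular unipotent class.

The sign suggests that the degree $d$ is the only one to contribute. A modular form of this was conjectured by Bonnafé and Rouquier [BR], and proved by Dudas when the Levi subgroup is a torus [Du]. For the other unipotent classes, the model is Lusztig's description of the intersection cohomology of Deligne-Lusztig varieties [Lu1]. There, the distance from the middle degree at which a character can occur is bounded by the $a$-invariant of its dual. That result rests on weights and on Kazhdan-Lusztig theory, and it gives no information on torsion.

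We prove a bound of this kind with modular coefficients, for every Levi subgroup and every representation of it, with no restriction on $p$, on $q$ or on $\ell\neq p$. The bound is governed by the morphism $G\times_P\overline CV\to G$, where $C$ is a unipotent class of the Levi subgroup. This is the unipotent part of the morphism on which [Bo] is built. Bonnafé works over the open set where it is finite, and we show that only the middle cohomology group survives over this set. Elsewhere, the dimension of the fibre bounds the number of additional degrees.

## Introduction to the results

Let $G$ be a connected reductive group with Frobenius endomorphism $F$, and let $P=LV$ be a parabolic subgroup whose Levi factor $L$ is $F$-stable. The variety
$$Y=\{gV\in G/V\mid g^{-1}F(g)\in V\,F(V)\}$$
has dimension $d=\dim V/(V\cap F(V))$. A representation $M$ of $L^F$ over $\overline{\mathbb F}_\ell$ defines a local system on $Y/L^F$. We write $H^j(M)$ for its $j$-th cohomology group with compact support, which is a representation of $G^F$.

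In §4 we attach an integer $a(S)$ to every non-zero representation $S$ of $G^F$. It is computed from the Brauer character of $S$, and it is the minimum of its values on the composition factors of $S$. Our main result (Theorems 5.1 and 5.3) says that $H^j(M)=0$ for $j<d$, that $a(H^d(M))=a(M)$, and that
$$a\bigl(H^{d+i}(M)\bigr)\ \geqslant\ a(M)+i\qquad\text{for all } i\geqslant 0 .$$

When $p$ is very good, this can be made more precise by means of the generalized Gel'fand-Graev modules $\Gamma_u$. Let $\mathrm{WF}(S)$ be the closure of the union of the classes of those $u$ for which $\mathrm{Hom}(\Gamma_u,S)\neq0$. Then $a(S)$ is the least dimension of a Springer fibre over $\mathrm{WF}(S)$, and we have (Theorem 6.3)
$$\mathrm{Hom}\bigl(\Gamma_u,H^{d+i}(M)\bigr)\neq0\quad\Longrightarrow\quad\dim\{xP\mid x^{-1}ux\in \mathrm{WF}(M)\,V\}\geqslant i .$$

We deduce that truncated Lusztig induction is an exact functor, and hence is positive on Brauer characters (Corollary 5.4). We also get a bound on the torsion in integral cohomology (Corollary 5.5), and on the length of the Deligne-Lusztig restriction of every $\Gamma_u$ (Corollary 6.4).

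The proof replaces weights by singular supports. In §1 we prove a microlocal weak Lefschetz lemma, and in §2 we apply it to intertwining functors. In §3 we read singular supports from Euler characteristics. In §4 a theorem of Eteve and Zhu gives an exact functor from representations of $G^F$ to perverse sheaves on $G$. In §5 we compute the image under this functor of the cohomology of $Y$, by a Mackey filtration. In §6 we translate the result in terms of unipotent classes.

## Notation

**Fields, varieties, sheaves.** Varieties are defined over an algebraic closure $\mathbb F$ of $\mathbb F_p$, and $\dim\varnothing=-\infty$. We fix a prime $\ell\ne p$ and put $\Lambda=\overline{\mathbb F}_\ell$. Modules are finitely generated. A *complex* is an object of the bounded derived category of constructible $\Lambda$-sheaves. It is defined over a finite subfield of $\Lambda$, so that results stated for finite coefficient fields apply. Functors are derived and Tate twists are omitted.

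We use Artin's theorem [BBD, §4.1] without comment. If $f$ is affine, then $f_*$ preserves ${}^pD^{\leqslant0}$ and $f_!$ preserves ${}^pD^{\geqslant0}$. If $f$ is an affine immersion, then both preserve perverse sheaves.

**Reductive group.** We fix a connected reductive group $G$, with Weyl group $W$, length function $l$ and sign character $\varepsilon$. Let $R=\bigoplus R^k$ be the symmetric algebra of $\mathbb Q\otimes X(T)$, for a maximal torus $T$. The unipotent radical of a Borel subgroup $B_?$ is denoted by $U_?$. The variety of Borel subgroups is $\mathcal B$, and $\nu=\dim\mathcal B$. Lie algebras are denoted by gothic letters, and the coadjoint action by $x\xi$. For $\xi\in\mathfrak g^*$ we put
$$\mathcal B_\xi=\{B\in\mathcal B\mid \xi|_{\mathfrak b}=0\}.$$

We also fix a parabolic subgroup $P=LV$, with opposite $LV^-$. If $\omega$ is a closed $L$-stable subset of $\mathfrak l^*$, we put
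$$\mathcal P_\xi(\omega)=\{xP\in G/P\mid (x^{-1}\xi)|_{\mathfrak v}=0\ \text{ and }\ (x^{-1}\xi)|_{\mathfrak l}\in\omega\}.$$

**Complexes on $G$.** We write $K*K'=m_!(K\boxtimes K')$, where $m$ is the multiplication. Complexes on subvarieties are extended by zero. If $N$ is a connected unipotent subgroup, then $\delta_N=\Lambda_N[\dim N]$.

If $\zeta\in T_g^*G$, we denote by $\mu(\zeta)$ and $\mu'(\zeta)$ the elements of $\mathfrak g^*$ obtained by pulling back $\zeta$ through $x\mapsto xg$ and $x\mapsto gx$ respectively. Thus $\mu(\zeta)=g\,\mu'(\zeta)$. Writing $SS$ for the singular support, we put
$$\Omega(K)=G\cdot\mu(SS\,K)=G\cdot\mu'(SS\,K)\ \subset\ \mathfrak g^* .$$

## 1. Preliminaries

### 1.A. Singular support

We gather the properties of singular supports and characteristic cycles that will be needed.

**Theorem 1.1 (Beilinson, Saito, Yatagawa).** *Let $K$ be a complex on a smooth variety $X$ of pure dimension $n$.*

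(a) *$SS\,K$ is a closed conical subset of $T^*X$ of pure dimension $n$. It is the union of the singular supports of the simple constituents of the ${}^pH^iK$* [Be].

(b) *$SS$ commutes with smooth pull-back, with direct image by a closed immersion, and with $\boxtimes$. If $f$ is proper and $\zeta\in SS(f_*K)$ lies over $y$, then $df_x^*\zeta\in SS\,K$ for some $x\in f^{-1}(y)$* [Be], [Sa2].

(c) *Let $i:X'\to X$ be a smooth divisor whose conormal bundle meets $SS\,K$ only in the zero section. Then $i^!K\simeq i^*K[-2]$, and every element of $SS(i^*K)$ is the restriction of an element of $SS\,K$* [Be], [Sa1, Proposition 8.13].

(d) *The characteristic cycle $CC\,K$ is additive in $K$, and commutes with smooth pull-back up to a sign given by the relative dimension. If $K$ is perverse, then $CC\,K$ is effective, with support $SS\,K$* [Sa1].

(e) *$CC$ commutes with direct image by a morphism of smooth projective varieties, provided that the direct image of $SS\,K$ has dimension at most that of the target* [Sa3, Theorem 2.2.5].

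(f) *If $j$ is an immersion and $\mathcal E$ is a local system of rank one and of order prime to $p$, then $CC(j_!\mathcal E)=CC(j_!\Lambda)$* [SY].

### 1.B. A Lefschetz lemma

The next lemma refines Theorem 1.1 (b) by taking the perverse degree into account.

**Lemma 1.2.** *Let $f:X\to S$ be a smooth projective morphism of smooth quasi-projective varieties, and let $K$ be a perverse sheaf on $X$. Let $\zeta\in T_s^*S$ and put*
$$Z=\{x\in f^{-1}(s)\mid df_x^*\zeta\in SS\,K\}.$$
*If $i\geqslant0$ and $\zeta\in SS({}^pH^if_*K)$, then $\dim Z\geqslant i$.*

Proof - The case $i=0$ follows from Theorem 1.1 (a) and (b). Let $i\geqslant1$, and argue by induction.

We first replace $X$ and $S$ by their products with $\mathbb A^1$, and $K$ by its shifted pull-back. This does not change $Z$. If $n$ denotes the new dimension of $X$, it ensures that the part of $SS\,K$ lying over $f^{-1}(s)$ has dimension at most $n-1$.

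Embed $X$ in a projective space. Say that a hyperplane is *tangent* to a non-zero covector $\eta\in T_x^*X$ if it contains $x$ and the differential at $x$ of its local equation lies in $\mathbb F\eta$. These hyperplanes form a linear subspace of codimension $n$. So a general hyperplane $H$ has the following properties:

1. $H$ is tangent to no non-zero element of $SS\,K$. Indeed, the projectivization of $SS\,K$ has dimension at most $n-1$.
2. $H$ is tangent to no non-zero covector of the form $\eta-df_x^*\zeta$, with $x\in f^{-1}(s)$ and $\eta\in SS\,K\cap T^*_xX$.
3. $H$ is transversal to $f^{-1}(s)$ and contains no irreducible component of $Z$.

After shrinking $S$ around $s$, the restriction $f'$ of $f$ to $X'=X\cap H$ is smooth. Let $\iota:X'\to X$ be the inclusion and put $K'=\iota^*K[-1]$. Since $X'$ is a divisor, $K'\in{}^pD^{\geqslant0}$ and $\iota^!K[1]\in{}^pD^{\leqslant0}$. By (1) and Theorem 1.1 (c), these two complexes are isomorphic, so $K'$ is perverse.

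The complement of $X'$ is affine over $S$. Since $i\geqslant 1$, the morphism $\iota_*\iota^!K\to K$ therefore induces a surjection
$${}^pH^{i-1}f'_*K'\longrightarrow{}^pH^if_*K .$$
Hence $\zeta\in SS({}^pH^{i-1}f'_*K')$. By induction, the set $Z'$ attached to $(f',K',\zeta)$ has dimension at least $i-1$. By (2) and Theorem 1.1 (c), we have $Z'\subset Z\cap H$. Now (3) gives $\dim Z\geqslant i$. ∎

### 1.C. Springer fibres

The following result is due to Spaltenstein in the case of the group [Sp, II.1]. We recall his argument, to make clear that it applies to $\mathfrak g^*$ in any characteristic.

**Lemma 1.3 (Spaltenstein).** *The variety $\mathcal B_\xi$ is equidimensional.*

Proof - Let $B,B'\in\mathcal B_\xi$. If $B''$ lies on a minimal gallery between them, then $\mathfrak b''\subset\mathfrak b+\mathfrak b'$, so $B''\in\mathcal B_\xi$. It is therefore enough to prove the following: if $B$ lies on a component $X$ of maximal dimension, and if $B$ and $B'$ lie on a line of type $s$ for a simple reflection $s$, then $B'$ lies on a component of maximal dimension.

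Let $X'$ be the union of the lines of type $s$ which meet $X$. Either $X'=X$, and we are done, or $X'$ is irreducible of dimension $\dim X+1$. If $B''\in X'$, then $\xi$ vanishes on the nilradical $\mathfrak n''$ of the parabolic subalgebra of type $s$ containing $\mathfrak b''$. A computation in semisimple rank one shows that $B''\in\mathcal B_\xi$ if and only if $\xi$ vanishes on the line $\mathfrak u''/\mathfrak n''$. So $X'\cap\mathcal B_\xi$ is the zero set of a section of a line bundle on $X'$. All its components have dimension at least $\dim X$, and one of them contains $B'$. ∎

**Lemma 1.4.** *Assume that $\dim\mathcal B^L_\eta\geqslant a$ for every $\eta\in\omega$, where $\mathcal B^L_\eta$ is the Springer fibre for $L$. Then $\dim\mathcal B_\xi\geqslant\dim\mathcal P_\xi(\omega)+a$.*

Proof - The fibre of $\mathcal B_\xi\to G/P$ over a point $xP$ of $\mathcal P_\xi(\omega)$ is isomorphic to $\mathcal B^L_\eta$, where $\eta=(x^{-1}\xi)|_{\mathfrak l}$. ∎

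## 2. Intertwining functors

### 2.A. The set-up

Let $B_1$ and $B'$ be Borel subgroups. A *cell* is a double coset $j_C:C=B_1gB'\hookrightarrow G$. It is the product of a torus and an affine space. A *Kummer sheaf* is a local system of rank one and of order prime to $p$.

Let $\mathcal D(B_1,B')$ be the category of complexes whose cohomology sheaves are, on every cell, successive extensions of Kummer sheaves. It is stable under perverse truncation. Its simple perverse objects $K$ are the intermediate extensions of Kummer sheaves on cells. Each of them is equivariant: its pull-back by the action $B_1\times G\to G$ is $\mathcal F\boxtimes K$ for a Kummer sheaf $\mathcal F$ on $B_1$, and similarly on the right. In particular,
$$\mu(SS\,K)\subset\mathfrak b_1^\perp\qquad\text{for all }K\in\mathcal D(B_1,B').$$

Let $B_2$ be another Borel subgroup. Choose a maximal torus in $B_1\cap B_2$, and let $N=U_2\cap U_1^-$. We call $\dim N$ the *distance* from $B_1$ to $B_2$. Define
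$$I^!_{B_1\to B_2}K=\delta_N*K,\qquad I^*_{B_1\to B_2}K=m_*(\delta_N\boxtimes K).$$
These are functors $\mathcal D(B_1,B')\to\mathcal D(B_2,B')$. Convolution on the right gives, in the same way, functors $J^!$ and $J^*$ which change the second Borel subgroup. The following facts are well known.

**Proposition 2.1.** (a) *For $?\in\{!,*\}$, we have $I^?_{B_2\to B_3}I^?_{B_1\to B_2}\simeq I^?_{B_1\to B_3}$ whenever the distances add up. The same holds for $J$.*

(b) *$I^!_{B_1\to B_2}$ and $I^*_{B_2\to B_1}$ are inverse equivalences, and the same holds for $J$. The functors $I$ commute with the functors $J$.*

(c) *$I^!$ and $J^!$ preserve ${}^pD^{\geqslant0}$, while $I^*$ and $J^*$ preserve ${}^pD^{\leqslant0}$.*

(d) *If $B''$ is opposite to $B'$, then $J^*_{B'\to B''}$ maps the objects $j_{C!}\mathcal E[\dim C]$ of $\mathcal D(B_1,B')$, with $\mathcal E$ Kummer, bijectively onto the objects $j_{C*}\mathcal E[\dim C]$ of $\mathcal D(B_1,B'')$.*

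Proof - Assertion (a) follows from the product decomposition of the groups $N$, and (c) is Artin's theorem.

The two functors in (b) are adjoint. To check that the unit and counit are isomorphisms, we may assume that the distance is $1$ and that $K$ is simple. This is the usual computation on $\mathbb P^1$ (see [BBM, §2] and [LY, §3]), which does not depend on the coefficient field. The functors $I^!$ and $J^!$ commute by associativity, and this extends to their inverses.

For (d), write $C=B_1gB'$ in such a way that $B_g=g^{-1}B_1g$ contains the torus $B'\cap B''$. Then $j_{C!}\mathcal E[\dim C]=J^!_{B_g\to B'}K_0$, where $K_0$ is a shifted Kummer sheaf on the closed set $B_1g$. By (a) and (b), its image under $J^*_{B'\to B''}$ is $J^*_{B_g\to B''}K_0$, which has the required form. ∎

### 2.B. Effect on singular supports

Let $K$ be a simple perverse sheaf in $\mathcal D(B_1,B')$, and let $?\in\{!,*\}$. Consider the immersion
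$$\iota:N\times G\to G/B_1\times G,\qquad (n,y)\mapsto(nB_1,ny),$$
and put $\tilde K=\iota_?(\delta_N\boxtimes K)$. Then $I^?K$ is the direct image of $\tilde K$ by the second projection, which is proper.

By the equivariance of $K$ and the Künneth formula, the pull-back of $\tilde K$ by the smooth map
$$G\times G\to G/B_1\times G,\qquad (x,y)\mapsto(xB_1,xy),$$
has the form $K_1\boxtimes K$. Theorem 1.1 (b) therefore gives:

$(\ast)$ *If the covector $(0,\zeta)$ at $(xB_1,g)$ lies in $SS\,\tilde K$, then the left translate of $\zeta$ by $x^{-1}$ lies in $SS\,K$.*

This translation does not change $\mu'(\zeta)$, and it replaces $\mu(\zeta)$ by $x^{-1}\mu(\zeta)$.

**Lemma 2.2.** *The functors $I$ preserve the set $\mu'(SS\,K)$, and the functors $J$ preserve the set $\mu(SS\,K)$. In particular, all of them preserve $\Omega(K)$.*

Proof - By $(\ast)$ and Theorem 1.1 (a) and (b), we have $\mu'(SS\,I^?K)\subset\mu'(SS\,K)$ for every $K$. Equality follows from Proposition 2.1 (b). The case of $J$ is symmetric. ∎

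### 2.C. The parabolic estimate

**Proposition 2.3.** *Let $B_L$ be a Borel subgroup of $L$, let $B_1=B_LV$, and assume that $B_2\cap L=B_L$. Let $K\in\mathcal D(B_1,B')\cap{}^pD^{\leqslant0}$ be such that $\eta|_{\mathfrak l}\in\omega$ for every $\eta\in\mu(SS\,K)$. If $i\geqslant 0$ and*
$$\xi\in\Omega\bigl({}^pH^i\,I^!_{B_1\to B_2}K\bigr),$$
*then $\dim\mathcal P_\xi(\omega)\geqslant i$.*

Proof - Every constituent of ${}^pH^iI^!K$ is a constituent of ${}^pH^{i+k}I^!K'$, for some $k\geqslant0$ and some constituent $K'$ of ${}^pH^{-k}K$. So we may assume that $K$ is a simple perverse sheaf. After conjugating $\xi$, we may also assume that $\xi=\mu(\zeta)$, with $\zeta\in SS({}^pH^iI^!K)$.

We take the maximal torus in $B_L$, so that $N\subset V^-$. Let $r:G/B_1\times G\to G/P\times G$ be the projection. Then $r\circ\iota$ is an affine immersion, so $r_*\tilde K$ is perverse. Apply Lemma 1.2 to this sheaf and to the projection $G/P\times G\to G$. It shows that the set $Z$ of those $xP$ at which $(0,\zeta)$ lies in $SS(r_*\tilde K)$ has dimension at least $i$.

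By Theorem 1.1 (b) and $(\ast)$, every point of $Z$ has a representative $x$ such that $x^{-1}\xi\in\mu(SS\,K)$. Then $x^{-1}\xi$ vanishes on $\mathfrak v$, and its restriction to $\mathfrak l$ lies in $\omega$. Hence $Z\subset\mathcal P_\xi(\omega)$. ∎

## 3. Characteristic cycles and the Weyl group

We show in this section how to read $\Omega(K)$ from the stalks of $K$. Over $\mathbb C$, the ideas go back to Kashiwara and Tanisaki [KT], to Joseph [Jo] and to Ginzburg [CG].

### 3.A. An operator on $R$

Let $j_w:O_w\hookrightarrow\mathcal B\times\mathcal B$, for $w\in W$, be the $G$-orbits. The union of their conormal bundles is the Steinberg variety
$$\mathcal Z=\{(B,B',\xi)\mid B,B'\in\mathcal B_\xi\},$$
which has pure dimension $2\nu$.

Let $K\in\mathcal D(B_1,B')$. We label the cell $B_1gB'$ by the orbit of $(B_1,gB'g^{-1})$. Let $\chi_w(K)$ be the Euler characteristic of the stalks of $K$ on the cell labelled $w$, and put
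$$\theta(K)=\sum_{w\in W}\varepsilon(w)\chi_w(K)\,w\in\mathbb ZW,\qquad z(K)=\sum_{w\in W}\chi_w(K)\,CC(j_{w!}\Lambda).$$

Consider the smooth surjection $G\times G\to\mathcal B\times\mathcal B$, $(x,g)\mapsto({}^xB_1,{}^{xg}B')$. By Theorem 1.1 (d) and (f), the pull-back of $z(K)$ through this map is $\pm CC(\Lambda\boxtimes K)$. Therefore:

$(\ast\ast)$ *If $K$ is perverse, then $\pm z(K)$ is an effective cycle on $\mathcal Z$, and its support projects onto $\Omega(K)$. In particular, $\Omega(K)$ is closed.*

The rational $G$-equivariant Chow ring of $T^*\mathcal B$ is $R$. Let $p_1,p_2:\mathcal Z\to T^*\mathcal B$ be the two projections. A cycle $z$ of dimension $2\nu$ on $\mathcal Z$ defines an operator of degree zero on $R$, namely
$$\Phi(z)(h)=p_{1*}(p_2^*h\cap z).$$

**Lemma 3.1.** *The operator $\Phi(z(K))$ is the action of $(-1)^\nu\theta(K)$.*

Proof - Put $\Phi_w=\Phi(CC(j_{w!}\Lambda))$. Then $\Phi_1=(-1)^\nu$. It is enough to show that $\Phi_{ws}=-\Phi_w\circ s$ when $s$ is a simple reflection and $ws>w$.

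Let $\alpha$ be the root of $s$, let $\mathcal B_s$ be the variety of parabolic subgroups of type $s$, and let $\pi:\mathcal B\times\mathcal B\to\mathcal B\times\mathcal B_s$ be the projection. Let $A$ be a $G$-equivariant complex on $\mathcal B\times\mathcal B$. The direct image of $SS\,A$ lies in the union of the conormal bundles of the finitely many $G$-orbits, so Theorem 1.1 (e) applies to $\pi_*A$.

Let $D=\mathcal B\times_{\mathcal B_s}T^*\mathcal B_s$. It is a divisor of class $\pm\alpha$ in $T^*\mathcal B$, and a $\mathbb P^1$-bundle over $T^*\mathcal B_s$. Up to a sign independent of $A$, the cycle $CC(\pi^*\pi_*A)$ is obtained from $CC\,A$ by restricting to $D$ in the second factor, pushing forward to $T^*\mathcal B_s$, and pulling back to $D$. The corresponding operator on $R$ is $h\mapsto\pm\alpha\cdot(h-sh)/\alpha$. By the projection formula,
$$\Phi(CC(\pi^*\pi_*A))=\kappa\,\Phi(CC\,A)\circ(1-s),$$
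where the sign $\kappa$ is independent of $A$.

In the Grothendieck group we have $(\pi^*\pi_*)^2=2\pi^*\pi_*$. Since $(1-s)^2=2(1-s)$, this forces $\kappa=1$. Finally, $\pi^*\pi_*j_{w!}\Lambda$ is the constant sheaf on $O_w\cup O_{ws}$. Thus $\Phi_w+\Phi_{ws}=\Phi_w\circ(1-s)$, as required. ∎

**Proposition 3.2.** *If $K\in\mathcal D(B_1,B')$ is perverse and non-zero, then*
$$\min_{\xi\in\Omega(K)}\dim\mathcal B_\xi=\min\{k\mid\theta(K)R^k\neq0\}.$$

Proof - Write $\pm z(K)=\sum m_t[\mathcal Z_t]$ with $m_t>0$. Let $k_t$ be the dimension of the general fibre of $\mathcal Z_t\to p_1(\mathcal Z_t)$. It is also the codimension of $p_1(\mathcal Z_t)$ in $T^*\mathcal B$.

A general point of $\mathcal Z_t$ lies on no other component of $\mathcal Z$. By Lemma 1.3, $k_t$ is therefore the value of $\dim\mathcal B_\xi$ at such a point. By semicontinuity, this is the least value of $\dim\mathcal B_\xi$ on $\mathcal Z_t$. So, by $(\ast\ast)$, the left-hand side is $a=\min k_t$.

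If $k<k_t$, then $\Phi([\mathcal Z_t])$ kills $R^k$ for dimension reasons. Now let $h\in R^1$ be the class of an ample line bundle on $\mathcal B$. Then $\pm\Phi(z(K))(h^a)$ is a combination with positive coefficients of the classes $[p_1(\mathcal Z_t)]$ for which $k_t=a$. Each of these is the $T$-equivariant class of a closed $B$-stable subvariety of $\mathfrak b^\perp$, hence a non-empty sum of products of weights of $\mathfrak b^\perp$. These weights lie in an open half-space, so the combination is not zero. We conclude by Lemma 3.1. ∎

### 3.B. Acceptable primes

We use the notion of an *acceptable* prime from [Ta, §6] and [Le]. Very good primes are acceptable, all primes are acceptable for $GL_n$, and the property passes to Levi subgroups.

If $p$ is acceptable, an invariant form and a Springer isomorphism identify the nilpotent cone of $\mathfrak g^*$ with the unipotent variety of $G$. This identification is compatible with $L$ and with the projection $P\to L$. For $E\in\operatorname{Irr}W$, let $C_E$ be the class attached to $E$ by the Springer correspondence, normalized so that the trivial representation gives the regular class.

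**Proposition 3.3.** *Assume that $p$ is acceptable and that $K\in\mathcal D(B_1,B')$ is perverse. Then $\Omega(K)$ is the union of the $\overline{C_E}$, for those $E$ such that $\theta(K)E\neq0$.*

Proof - The endomorphism algebra of the Springer sheaf is $\overline{\mathbb Q}_\ell W$ [BM]. It is also the space of cycles of dimension $2\nu$ on $\mathcal Z$ [CG, Chapter 8]. It acts faithfully on $H_G^*(T^*\mathcal B)=\overline{\mathbb Q}_\ell\otimes R$: in the first description this is the natural action of $W$, and in the second it is $\Phi$. By Lemma 3.1, $z(K)$ corresponds to $\pm\theta(K)$.

Let $\mathcal U$ be a $G$-stable open subset of the nilpotent cone. A cycle vanishes over $\mathcal U$ if and only if the corresponding endomorphism vanishes on $\mathcal U$. This means that it kills every $E$ such that $C_E\subset\mathcal U$. The proposition now follows from $(\ast\ast)$. ∎

## 4. Representations of the finite group

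*For the rest of the paper, $F:G\to G$ is a Frobenius endomorphism for an $\mathbb F_q$-structure.*

### 4.A. The invariant $a$

Let $T_w$ be a maximal torus of type $w$, and let $Q_w$ be its Green function. If $S$ is a $\Lambda G^F$-module with Brauer character $\varphi_S$, we put
$$c_w(S)=\frac{|T_w^F|}{|G^F|}\sum_{u\in G^F_{\rm uni}}Q_w(u)\varphi_S(u),\qquad \theta(S)=\sum_{w\in W}\varepsilon(w)c_w(S)\,w,$$
and
$$a(S)=\min\{k\mid\theta(S)R^k\neq0\},\qquad a(0)=\infty.$$
The same formulas define $a$ on ordinary characters. For instance, $a$ equals $\nu$ on the trivial character and $0$ on the Steinberg character.

By [DL, Proposition 7.5], we have $\dim S=|W|^{-1}\sum_wc_w(S)Q_w(1)$. Hence $\theta(S)\neq0$ whenever $S\ne0$.

### 4.B. Recollection

Let $B=TU$ be an $F$-stable Borel subgroup, where $T$ is $F$-stable. Let
$$Y(\dot w)=\{gU\mid g^{-1}F(g)\in U\dot wU\}\longrightarrow X(w)\subset G/B$$
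be the usual Galois covering [DL].

**Theorem 4.1 (Eteve, Zhu).** *$H^j_c(Y(\dot w),\Lambda)=0$ for $j<l(w)$.*

When $q$ is at least the Coxeter number, this follows from the affineness of $X(w)$ [DL, Theorem 9.7]. In general, it follows from the theorem that tilting representations are projective modules placed in degree $0$ ([Et, §1.2], see also [Zh]). Indeed, in the language of [Et], the complex $R\Gamma_c(Y(\dot w),\Lambda)[l(w)]$ is the image of a sum of standard objects. Each of these embeds in a tilting object, with a cokernel filtered by standard objects of smaller length. One concludes by induction on $l(w)$.

Over a group algebra with coefficients in $\Lambda$, a perfect complex whose cohomology lies in degrees $\geqslant k$ is represented by projective modules placed in degrees $\geqslant k$. So Theorem 4.1 has the following consequence.

**Corollary 4.2.** *Let $S$ be a $\Lambda G^F$-module, and let $\mathcal F$ be a local system on $X(w)$ which becomes constant on $Y(\dot w)$. Then $R\Gamma_c(Y(\dot w),\Lambda)\otimes^{\mathbb L}_{\Lambda G^F}S$ and $R\Gamma_c(X(w),\mathcal F)$ have no cohomology in degrees $<l(w)$.*

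### 4.C. An exact functor

The Lang map $\lambda:G\to G$, $y\mapsto yF(y)^{-1}$, is a $G^F$-torsor. It attaches to each $\Lambda G^F$-module $S$ a local system $\mathcal L_S$ on $G$. These are exactly the sheaves which are equivariant for the $F$-conjugation $g\mapsto xgF(x)^{-1}$.

Let $B\supset T$ be any Borel subgroup and maximal torus. For a complex $K$ on $G$, we put
$$h(K)=\delta_U*K[\dim G],\qquad \Pi(K)=J^*_{F(B)\to F(B^-)}\,h(K).$$
We abbreviate $h(\mathcal L_S)$ and $\Pi(\mathcal L_S)$ to $h(S)$ and $\Pi(S)$.

The complex $h(S)$ is equivariant for $U$ acting by left translation and for $B$ acting by $F$-conjugation. The resulting action is transitive on each cell $BgF(B)$, and the component groups of its stabilizers are abelian of order prime to $p$. Hence $h(S)\in\mathcal D(B,F(B))$.

Changing $(B,T)$ only transports $\Pi(S)$ by an $F$-conjugation. So the set
$$\Omega(S)=\Omega(\Pi(S))$$
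depends only on $S$.

The next result is a reformulation of the theorem of Eteve and Zhu. It is the Frobenius-twisted analogue of a property of character sheaves proved in [BFO] and [CY].

**Proposition 4.3.** *The complex $\Pi(S)$ is perverse. Hence $S\mapsto\Pi(S)$ is an exact functor.*

Proof - Take $B$ and $T$ to be $F$-stable, and let $C=B\dot wB$, so that $\dim C=\dim B+l(w)$.

The map $\lambda^{-1}(U\dot w)\to Y(\dot w)$, $y\mapsto y^{-1}U$, is, up to a universal homeomorphism, the quotient by a free action of a connected unipotent group of dimension $\nu-l(w)$. Therefore
$$h(S)_{\dot w}\simeq R\Gamma_c(Y(\dot w),\Lambda)\otimes^{\mathbb L}_{\Lambda G^F}S\,[\dim B+2l(w)].\tag{4.4}$$
By Corollary 4.2, this lies in degrees $\geqslant-\dim C$. So $h(S)$ is a successive extension of objects $j_{C!}\mathcal E[\dim C-k]$, with $\mathcal E$ Kummer and $k\geqslant0$. By Proposition 2.1 (d), we get $\Pi(S)\in{}^pD^{\geqslant0}$.

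To prove that $\Pi(S)\in{}^pD^{\leqslant0}$, we must show that it has no non-zero morphism to an object $j_{C'*}\mathcal E'[\dim C'-k]$ with $k>0$. By Proposition 2.1 (b) and (d), this amounts to the vanishing of
$$\mathrm{Hom}\bigl(h(S),j_{C!}\mathcal E[\dim C-k]\bigr)=\mathrm{Hom}\bigl(\mathcal L_S,j_{C!}\mathcal E[l(w)-k]\bigr).$$
The equality holds because $K\mapsto\delta_U*K[\nu]$ is left adjoint to the inclusion of the $U$-equivariant complexes. By descent along $\lambda$, it is enough to show that $H^j(G,\lambda^*j_{C!}\mathcal E)=0$ for $j<l(w)$.

The sheaf $\lambda^*j_{C!}\mathcal E$ is equivariant under left translation by $B$, with respect to some Kummer sheaf on $B$. Push it forward through $\rho:G\to G/B$, $y\mapsto y^{-1}B$. If that Kummer sheaf is non-trivial, we get zero. Otherwise $\lambda^*\mathcal E$ descends to a local system $\mathcal F$ on $X(w)$, and each $R^b\rho_*$ is a sum of copies of $\mathcal F$, extended by zero. Since $\mathcal E$ is constant on $U\dot wU$, the local system $\mathcal F$ becomes constant on $Y(\dot w)$. Corollary 4.2 completes the proof. ∎

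**Corollary 4.5.** *Let $S\neq0$, and let $w_0$ be the longest element of $W$. Then $\theta(\Pi(S))=\pm\theta(S)w_0$. Consequently $\Pi(S)\neq0$, the set $\Omega(S)$ is closed, and*
$$a(S)=\min_{\xi\in\Omega(S)}\dim\mathcal B_\xi .$$
*Moreover, $a(S)$ is the minimum of the values of $a$ on the composition factors of $S$.*

Proof - The Lefschetz number of an element of $G^F$ on $Y(\dot w)$ is given by $|T_w^F|Q_w$ on unipotent elements, and is zero elsewhere [DL, Theorem 4.2]. So (4.4) gives $\chi_w(h(S))=(-1)^{\dim B}c_w(S)$.

Next, $h(S)=J^!_{B^-\to B}\Pi(S)$. Kummer sheaves do not affect Euler characteristics, and the convolution of characteristic functions of cells, computed with Euler characteristics, is the multiplication of $\mathbb ZW$. So this functor multiplies $\theta$ by $\pm w_0$.

The other assertions follow from $(\ast\ast)$ and from Propositions 3.2 and 4.3. ∎

## 5. Cohomology of Deligne-Lusztig varieties

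**Hypothesis and notation.** *We now assume that $L$ is $F$-stable, and we fix a non-zero $\Lambda L^F$-module $M$. We define $Y$, $d$ and $H^j(M)$ as in the introduction. We put $V'=F(V)$. We fix $F$-stable subgroups $T\subset B_L$, a maximal torus and a Borel subgroup of $L$, and we use them to define $h_L(M)$, $\Pi_L(M)$ and $\omega=\Omega(M)\subset\mathfrak l^*$.*

### 5.A. The main theorem

**Theorem 5.1.** (a) *$H^j(M)=0$ for $j<d$.*

(b) *If $i\geqslant0$ and $\xi\in\Omega(H^{d+i}(M))$, then $\dim\mathcal P_\xi(\omega)\geqslant i$.*

(c) *If $\mathcal P_\xi(\omega)$ is finite and non-empty, then $\xi\in\Omega(H^d(M))$.*

Proof - *First step: a complex on $G$.* Let $N_0=V'\cap V^-$ and $N_1=V\cap V'^-$. Both have dimension $d$. Multiplication gives isomorphisms
$$V\times L\times N_0\ \simeq\ P\,F(P)\ \simeq\ N_1\times L\times V',$$
which define the same projection $\pi:PF(P)\to L$. The sheaf
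$$\pi^*\mathcal L_M=\Lambda_V*\mathcal L_M*\Lambda_{N_0}$$
is equivariant for $F$-conjugation by $P$. So it defines a sheaf on $G\times_PPF(P)$. Let $\mathcal C$ be its direct image with compact support under the map $(x,y)\mapsto xyF(x)^{-1}$.

This map is $G$-equivariant, and its fibre over $1$ is $Y/L^F$, equipped with the local system defined by $M$. So the cohomology sheaves of $\mathcal C$ are the $\mathcal L_{H^j(M)}$. By Proposition 4.3,
$${}^pH^j\,\Pi(\mathcal C)=\Pi(H^j(M)).\tag{5.2}$$

*Second step: the Mackey filtration.* We define $\Pi$ using a Borel subgroup $B$ containing $T$. The $U$-orbits on $G/P$ are represented by elements $x\in N_G(T)$ such that $B_x=x^{-1}Bx$ satisfies $B_x\cap L=B_L$. This stratification makes $\mathcal C$ a successive extension of complexes $\mathcal C_x$.

Fix $x$, and transport everything by $g\mapsto x^{-1}gF(x)$. This replaces $B$ by $B_x$, and changes neither perverse degrees nor the sets $\Omega$. Put $N_x=U_x\cap V^-$, which maps isomorphically onto $U_xP/P$. Then $\mathcal C_x$ is the direct image with compact support of $\Lambda_{N_x}\boxtimes\pi^*\mathcal L_M$ under $(n,y)\mapsto nyF(n)^{-1}$. Convolution with $\delta_{U_x}$ absorbs the left factor $n$, and $F$ is a universal homeomorphism. Hence
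$$h(\mathcal C_x)=\delta_{U_x}*\Lambda_V*\mathcal L_M*\Lambda_{N_0}*\Lambda_{F(N_x)}[\dim G].$$

Now $U_x=N_x\,U_L\,(U_x\cap V)$, the group $U_L$ normalizes $V$, and
$$\delta_{U_x\cap V}*\Lambda_V=\Lambda_V[\dim N_x-\dim V].$$
Since $\dim G=\dim L+2\dim V$, we get
$$h(\mathcal C_x)[d]=\delta_{N_x}*\delta_V*h_L(M)*\delta_{N_0}*\delta_{F(N_x)} .$$

By Proposition 2.1 (b) applied in $L$, we have $h_L(M)=\Pi_L(M)*\delta_{U_L}$. Put $B_1=B_LV$ and $B'=B_L^-V'$, and let
$$A=\delta_V*\Pi_L(M)*\delta_{N_0}=\delta_{N_1}*\Pi_L(M)*\delta_{V'}\ \in\ \mathcal D(B_1,B').$$
This is the shifted pull-back of $\Pi_L(M)$ to the affine variety $PF(P)$, extended by zero. By Proposition 4.3 applied in $L$, it is perverse. As $U_L$ normalizes $N_0$, we obtain
$$h(\mathcal C_x)[d]=I^!_{B_1\to B_x}\,J^!_{B'\to F(B_x)}\,A .$$

The Borel subgroup $B'$ contains $T$, so it lies on a minimal gallery from $F(B_x)$ to $F(B_x^-)$. By Proposition 2.1 (a) and (b), the complex $K_x=\Pi(\mathcal C_x)[d]$ is therefore given by
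$$K_x=I^!_{B_1\to B_x}\,J^*_{B'\to F(B_x^-)}\,A .$$

*Third step: proof of* (a). Let $A_1=\Pi_L(M)*\delta_{V'}$, a perverse sheaf supported on $F(P)$. Then $A=I^!_{B_LV'\to B_1}A_1$.

The unipotent group which defines $J^*_{B'\to F(B_x^-)}$ is contained in $V'^-$. So its product with $F(P)$ maps to $G$ by an affine immersion, and $J^*A_1$ is perverse. By Proposition 2.1 (b) and (c), $K_x=I^!I^!J^*A_1$ lies in ${}^pD^{\geqslant0}$. This holds for every $x$. So (a) follows from (5.2) and Corollary 4.5.

*Fourth step: proof of* (b). Let $A_0=\delta_V*\Pi_L(M)$, a perverse sheaf supported on $P$. Then $A=J^!_{B_L^-V\to B'}A_0$. By Theorem 1.1 (b),
$$\mu(SS\,A_0)=\{\eta\in\mathfrak g^*\mid\eta|_{\mathfrak v}=0\ \text{ and }\ \eta|_{\mathfrak l}\in\mu(SS\,\Pi_L(M))\}.$$
By Lemma 2.2, this set is also $\mu(SS\,J^*A)$. Moreover $J^*A\in{}^pD^{\leqslant0}$.

So Proposition 2.3 applies to $J^*A$: if $\xi\in\Omega({}^pH^iK_x)$, then $\dim\mathcal P_\xi(\omega)\geqslant i$. By (5.2), every constituent of $\Pi(H^{d+i}(M))$ is a constituent of some ${}^pH^iK_x$. This proves (b).

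*Fifth step: proof of* (c). By Lemma 2.2 and the formula for $\mu(SS\,A_0)$,
$$\Omega(K_x)=\Omega(A_0)=\{\xi\mid\mathcal P_\xi(\omega)\neq\varnothing\}.$$
Assume that $\mathcal P_\xi(\omega)$ is finite and non-empty. We work modulo the Serre subcategory of the perverse sheaves $K$ such that $\xi\notin\Omega(K)$. By the two previous steps, ${}^pH^iK_x$ becomes zero for $i\neq0$. Hence ${}^pH^0K_x$ does not become zero, and $\Pi(H^d(M))$ becomes a successive extension of the ${}^pH^0K_x$. So $\xi\in\Omega(H^d(M))$. ∎

**Theorem 5.3.** *We have $a(H^d(M))=a(M)$. For $i\geqslant0$, every composition factor $S$ of $H^{d+i}(M)$ satisfies*
$$a(S)\geqslant a(M)+i .$$

Proof - By Corollary 4.5 applied in $L$, and by Lemma 1.4,
$$\dim\mathcal B_\xi\geqslant a(M)+\dim\mathcal P_\xi(\omega)\qquad\text{for all }\xi .$$
The second assertion follows from this, from Theorem 5.1 (b) and from Corollary 4.5.

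Let $A_0$ be as in the previous proof. Then $\theta(A_0)=\pm\theta(\Pi_L(M))$, where the Weyl group of $L$ is viewed as a subgroup of $W$. The algebra $R$ is the same for $L$ and for $G$. So Proposition 3.2 provides $\xi\in\Omega(A_0)$ such that $\dim\mathcal B_\xi=a(M)$. The set $\mathcal P_\xi(\omega)$ is then non-empty, and it is finite by the inequality above. By Theorem 5.1 (c), $\xi\in\Omega(H^d(M))$. Hence $a(H^d(M))\leqslant a(M)$. ∎

### 5.B. Consequences

By Corollary 4.5, the $\Lambda G^F$-modules $S$ such that $a(S)\geqslant k$ form a Serre subcategory, which we denote by $\mathcal M_k(G^F)$. Recall that the Lusztig induction of $\varphi_M$ is
$$R_{L\subset P}^G\varphi_M=\sum_j(-1)^j\varphi_{H^j(M)}.$$

**Corollary 5.4.** (a) *For every $k$, the functor $H^d$ induces an exact and faithful functor*
$$\mathcal M_k(L^F)/\mathcal M_{k+1}(L^F)\longrightarrow\mathcal M_k(G^F)/\mathcal M_{k+1}(G^F).$$

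(b) *Write $(-1)^dR_{L\subset P}^G\varphi_M=\sum n_S\varphi_S$, where $S$ runs over the simple modules. Then $n_S=0$ if $a(S)<a(M)$. The $n_S$ such that $a(S)=a(M)$ are non-negative and not all zero.*

Proof - The functor $H^d$ is left exact by Theorem 5.1 (a). By Theorem 5.3, it preserves $a$, and the functors $H^j$ with $j>d$ send $\mathcal M_k(L^F)$ into $\mathcal M_{k+1}(G^F)$. Both assertions follow. ∎

**Corollary 5.5.** *Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, and let $\tilde M$ be an $\mathcal OL^F$-lattice with character $\chi$. Then the inequality $a\geqslant a(\chi)+i$ holds for every ordinary constituent of $H^{d+i}_c(Y/L^F,\tilde M)$, and for every composition factor of its torsion submodule.*

Proof - Take $M=\Lambda\otimes_{\mathcal O}\tilde M$. Then $\Lambda\otimes_{\mathcal O}H^{d+i}_c(Y/L^F,\tilde M)$ embeds in $H^{d+i}(M)$, and Theorem 5.3 applies. ∎

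Example 5.6 - The inequality of Theorem 5.3 can be an equality for large $i$. Assume that $F(P)$ is opposite to $P$, as happens for $L^F=U_1(q)\times U_{n-1}(q)$ in $U_n(q)$. Let $M$ be trivial. Then $d=\dim V$ and $a(M)=\nu-d$. The module $H^{2d}(M)$ contains the trivial module, for which $a=\nu=a(M)+d$. □

## 6. Generalized Gel'fand-Graev modules

*In this last section, $p$ is assumed to be acceptable for $G$, and we make the identifications of §3.B. There is still no condition on $q$, on $\ell\neq p$, or on the centre of $G$.*

### 6.A. Wave front sets

For a unipotent element $u\in G^F$, let $\Gamma_u$ be Kawanaka's generalized Gel'fand-Graev module over $\Lambda$. It is induced from a $p$-subgroup, so it is projective. Writing $\Gamma_u$ also for its character, we have $\dim\mathrm{Hom}(\Gamma_u,S)=\langle\Gamma_u,\varphi_S\rangle$. As in the introduction, $\mathrm{WF}(S)$ is the closure of the union of the $G$-classes of those $u$ for which this number is not zero.

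If $E\in\operatorname{Irr}W$ is $F$-stable, choose a real extension $\tilde E$ of $E$ to $W\rtimes\langle F\rangle$, and put
$$\gamma_E=\frac1{|W|}\sum_{w\in W}\varepsilon(w)\operatorname{Tr}(wF,\tilde E)\,|T_w^F|\,Q_w .$$

We need only the following consequence of Lusztig's formula for $\Gamma_u$ [Lu3, 7.3 and 7.5]. The formula was extended to acceptable primes by Taylor [Ta, §11]. We use only its part in the principal block of the generalized Springer correspondence, where the Green functions are the $Q_w$ for every $q$ [Sh].

**Theorem 6.1 (Lusztig, Taylor).** *For each $F$-stable $E$, there is a linear combination $\Gamma_E$ of the characters $\Gamma_u$, $u\in C_E^F$, such that*
$$\Gamma_E=\alpha_E\gamma_E+\sum_{E'}\beta_{E,E'}\gamma_{E'},\qquad\alpha_E\neq0,$$
*where $E'$ runs over the $F$-stable representations such that $C_E\subset\overline{C_{E'}}\setminus C_{E'}$. If $E$ corresponds to the trivial local system on $C_E$, then the coefficients of all the $\Gamma_u$ in $\Gamma_E$ may be taken positive.*

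**Proposition 6.2.** *For every $\Lambda G^F$-module $S$, we have $\mathrm{WF}(S)=\Omega(S)$.*

Proof - Put $m_E=\langle\gamma_E,\varphi_S\rangle$. Then
$$\varepsilon(w)c_w(S)=\sum_Em_E\operatorname{Tr}(wF,\tilde E).$$
So $\theta(S)E\neq0$ if and only if $E$ is $F$-stable and $m_E\neq0$. By Proposition 3.3 and Corollary 4.5, $\Omega(S)$ is the union of the $\overline{C_E}$ for these $E$.

By Theorem 6.1 and descending induction, $\gamma_E$ is a combination of characters $\Gamma_u$ such that the closure of the class of $u$ contains $C_E$. So $m_E=0$ if $C_E\not\subset\mathrm{WF}(S)$. This proves that $\Omega(S)\subset\mathrm{WF}(S)$.

Conversely, let $C$ be a class which is open in $\mathrm{WF}(S)$, and let $E$ correspond to the trivial local system on $C$. By the previous paragraph and the positivity in Theorem 6.1,
$$\alpha_Em_E=\langle\Gamma_E,\varphi_S\rangle>0 .$$
Hence $C\subset\Omega(S)$. ∎

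### 6.B. Induced classes

Consider the projective morphism
$$\bar\pi_M:G\times_P\mathrm{WF}(M)V\longrightarrow G,\qquad (x,y)\longmapsto xyx^{-1}.$$
Its image is the closure of the union of the classes induced from the classes contained in $\mathrm{WF}(M)$.

**Theorem 6.3.** (a) *If $\mathrm{Hom}(\Gamma_u,H^{d+i}(M))\neq0$, then*
$$0\leqslant i\leqslant\dim\bar\pi_M^{-1}(u).$$

(b) *$\mathrm{WF}(H^d(M))$ is the image of $\bar\pi_M$.*

(c) *Assume that $\mathrm{WF}(M)$ lies in the closure of the class of $v\in L$. If $\mathrm{Hom}(\Gamma_u,H^{d+i}(M))\neq0$, then*
$$2i\leqslant\dim C_G(u)-\dim C_L(v).$$
*In particular, if $u$ lies in the class induced from that of $v$, then $i=0$.*

Proof - By Proposition 6.2 applied in $L$, the variety $\mathcal P_\xi(\omega)$ is identified with $\bar\pi_M^{-1}(u)$ when $\xi$ corresponds to $u$. So (a) follows from Theorem 5.1 (a) and (b), and from Proposition 6.2.

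Lusztig's inequality ([Lu2, Proposition 1.2], recalled in [Bo, Lemma 1.1]) says the following. If $C'$ is the class of $v'\in L$, then
$$\dim\{xP\mid x^{-1}ux\in C'V\}\leqslant\tfrac12\bigl(\dim C_G(u)-\dim C_L(v')\bigr).$$
This gives (c), since induction of classes preserves the dimension of centralizers.

It also shows that $\bar\pi_M$ has finite fibres over a dense subset of its image. So (b) follows from (a) and from Theorem 5.1 (c). ∎

We finally come back to restriction. The Deligne-Lusztig restriction of $\Gamma_u$ is the perfect complex of right $\Lambda L^F$-modules
$$\mathcal R_u=\mathrm{Hom}_{\Lambda G^F}\bigl(\Gamma_u,R\Gamma_c(Y,\Lambda)\bigr).$$

**Corollary 6.4.** *The minimal complex of projective modules representing $\mathcal R_u$ lies in degrees $d,\dots,d+\dim\mathcal B_u$. If $M$ is simple, the projective cover of the dual of $M$ can occur in degree $d+i$ only if $\dim\bar\pi_M^{-1}(u)\geqslant i$.*

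Proof - The differentials of the minimal complex vanish after tensoring with $M$. So the multiplicity in question is $\dim\mathrm{Hom}(\Gamma_u,H^{d+i}(M))$, and Theorem 6.3 (a) applies. Moreover, $\dim\bar\pi_M^{-1}(u)\leqslant\dim\mathcal B_u$ by Lemma 1.4. ∎

Remark 6.5 - For $u$ regular, Corollary 6.4 is the concentration in degree $d$ predicted in [BR]. More generally, whenever $\bar\pi_M^{-1}(u)$ is finite, we have
$$\dim\mathrm{Hom}(\Gamma_u,H^d(M))=(-1)^d\langle\Gamma_u,R_{L\subset P}^G\varphi_M\rangle .$$
So, over the locus studied in [Bo], the question on modules reduces to a question on characters. We do not determine here how the right-hand side depends on the rational class of $u$. □
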